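# The entropy of cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a meromorphic self-map of a compact Kähler manifold with a strictly dominant dynamical degree $\lambda$ has topological entropy $\log\lambda$, as conjectured by Guedj. Over number fields we also construct the conjectured measure of maximal entropy, and show that it is mixing and describes the distribution of saddle points. Over $\mathbb C$ this part of the conjecture is false: some cohomologically hyperbolic quadratic polynomial maps of $\mathbb C^3$ have no measure of maximal entropy.

## 1. Introduction

Let $f$ be a dominant meromorphic self-map of a compact Kähler manifold $(X,\omega)$ of dimension $k$. Put
$$\deg_q(f^n)=\int (f^n)^*\omega^q\wedge\omega^{k-q},\qquad \lambda_q=\lim_n\deg_q(f^n)^{1/n}.$$
The map is *cohomologically hyperbolic* if, for some $p$,
$$\lambda:=\lambda_p>\lambda':=\max_{q\ne p}\lambda_q .$$
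The entropy $h_{\rm top}(f)$ is Bowen's entropy on the orbits avoiding the indeterminacy set $I(f)$. Invariant measures are probability measures giving no mass to $I(f)$; they satisfy $h_\nu\le h_{\rm top}(f)$. Let $S$ be the union of $I(f)$ and the critical set. An invariant measure is *adapted* if it integrates $\log\operatorname{dist}(\cdot,S)$.

Guedj [G1] conjectured that a cohomologically hyperbolic map has entropy $\log\lambda$ and a unique measure of maximal entropy, which is mixing, hyperbolic, and the limit distribution of saddle points. The measure $T_+\wedge\sigma_-$ of Coman and Guedj [CG], built for certain polynomial automorphisms with $\lambda_1>\lambda_2$, is an early instance of this programme.

**Previous results.** Dinh and Sibony [DS] proved $h_{\rm top}\le\log\max\lambda_q$. Equality holds for holomorphic maps (Gromov, Yomdin), but can fail for meromorphic ones [G1]. The conjecture is known for $p=k$ [G2, DNT1], so **we assume $1\le p<k$**.

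In this range, for maps with indeterminacy, the entropy formula was known for special classes or under additional hypotheses. The main cases are:

- Hénon maps and certain polynomial maps [BLS, G3];
- surface maps satisfying an energy condition [BD, Du, DDG], which holds for birational surface maps over number fields [JR];
- generic maps in certain families on $\mathbb P^k$ [dTV, V].

For general $f$, Xie [X] proved in the projective case that periodic points are Zariski dense, and $\log\lambda$ bounds the growth rate of the isolated ones [DNT2]. Li [Li] counted them for birational surface maps. Luo and Zhou [LZ] proved uniqueness among adapted measures under a sharp bound on periodic points, and obtained mixing and equidistribution when an adapted measure of entropy $\log\lambda$ is also known to exist.

**New results.** Let $\mathrm{Sad}_N$ be the set of fixed points of $f^N$ whose orbit avoids $S$ and which have $p$ multipliers of modulus $>1$ and $k-p$ of modulus $<1$.

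**Theorem A.** *Every cohomologically hyperbolic map satisfies*
$$h_{\rm top}(f)=\sup_{\nu\text{ ergodic, adapted}}h_\nu=\limsup_{N\to\infty}\frac1N\log\#\mathrm{Sad}_N=\log\lambda .$$
*There are compact invariant subsets of $X\setminus S$ with entropy arbitrarily close to $\log\lambda$.*

No algebraic stability, energy or genericity condition is assumed. In particular, Theorem A covers all polynomial automorphisms of $\mathbb C^3$ with $\lambda_1(f)\neq\lambda_1(f^{-1})$.

**Theorem B.** *Suppose moreover that $X\subset\mathbb P^a$ and $f$ are defined over a number field $K\subset\mathbb C$, and let $\omega$ be the Fubini–Study form. The measures $(f^n)_*(\omega+(f^{2n})^*\omega)^k$, normalized to mass one, converge to an invariant measure $\mu$ with the following properties.*

1. *It is adapted, charges no proper subvariety, and has entropy $\log\lambda$. It is the only adapted measure with this entropy.*
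2. *Its natural extension is Bernoulli. Its Lyapunov exponents satisfy $\chi_p\ge\frac12\log(\lambda/\lambda_{p-1})$ and $\chi_{p+1}\le-\frac12\log(\lambda/\lambda_{p+1})$.*
3. *As $N\to\infty$, $\#\mathrm{Sad}_N\asymp\lambda^N$ and $\mathrm{Sad}_N$ equidistributes towards $\mu$.*

**Theorem C.** *For $\theta$ in a residual subset of $\mathbb R$, the map of $\mathbb P^3$ given on $\mathbb C^3$ by*
$$F_\theta(x,y,z)=\big(z(x\cos\theta-z\sin\theta),\ xy,\ z(x\sin\theta+z\cos\theta)+xy\big)$$
*has $(\lambda_1,\lambda_2,\lambda_3)=(2,4,2)$ and no measure of maximal entropy.*

We do not settle uniqueness among non-adapted measures in Theorem B. Nor do we settle existence for surface maps or birational maps with transcendental coefficients.

The proof of Theorem A uses mixed degrees with weights that penalize orbits passing near the singularities. If the entropy were too small, suitably normalized weighted degrees would attain a maximum. At this maximum little mass lies near the singularities, and a convexity inequality of Xie gives a contradiction.

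## 2. Preliminaries

Write $\omega_j=(f^j)^*\omega$ and $\Omega_N=\sum_{j=0}^N\omega_j$. Integrals are computed on a Kähler modification on which all the maps involved are holomorphic, so these forms are smooth, closed and semipositive.

For $n\in\mathbb N^q$, put $\omega[n]=\omega_{n_1}\wedge\dots\wedge\omega_{n_q}$, $n^+=\max n_i$ and $n^-=\min n_i$. Let $\mathbf 1=(1,\dots,1)$. The numbers $s_q=\log(\lambda_q/\lambda_{q-1})$ are non-increasing, and $s_p>0>s_{p+1}$. Set $\Lambda(n)=\sum s_in_i^{\downarrow}$, where $n^\downarrow$ is the decreasing rearrangement of $n$.

### Degrees

The regularization theorem of [DS] gives the following. If $T,T'$ are positive closed currents of bidegrees $(q,q)$ and $(k-q,k-q)$, one of them smooth, then
$$\int (f^j)^*T\wedge T'\le C\deg_q(f^j)\,\|T\|\,\|T'\|,\tag{1}$$
where the integral is over the set where $f^j$ is a local biholomorphism. Applying this successively to the gaps $n_i^\downarrow-n_{i+1}^\downarrow$ gives, for every $\delta>0$,
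$$\int\omega[n]\wedge\omega^{k-q}\le C_\delta\, e^{\Lambda(n)+\delta n^+}.\tag{2}$$

The next lemma is a form of Xie's recursive inequality [X].

**Lemma 1.** *Let $J\subset\mathbb R\setminus\{s_1,\dots,s_k\}$ be compact. For all large $m$ and all $s\in J$, the class of $e^{-ms}\omega_{2m}+e^{ms}\omega_0-40\,\omega_m$ is big.*

*Proof.* Put $\alpha=e^{-ms}\omega_{2m}+e^{ms}\omega_0$ and $c_q=\lambda_qe^{-qs}$. Expanding and using (2),
$$\int\alpha^k\ge e^{mks-o(m)}\max_q c_q^{2m},\qquad \int\alpha^{k-1}\wedge\omega_m\le e^{mks+o(m)}\max_q(c_{q-1}c_q)^m .$$
The ratios $c_q/c_{q-1}=e^{s_q-s}$ stay away from $1$, so the second integral is exponentially smaller than the first. By [Po], nef classes with $\alpha^k>k\,\alpha^{k-1}\beta$ have $\alpha-\beta$ big. ∎

**Lemma 2.** *On a compact complex manifold, let $R$ be a product of smooth closed semipositive $(1,1)$-forms, of bidimension $(1,1)$. Let $\Phi$ be quasi-psh with $dd^c\Phi\ge-\sigma$, where $\sigma\geq0$ is smooth.*

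*(a) For smooth $u$,*
$$\int e^\Phi dd^cu\wedge R\le\operatorname{osc}(u)\int e^\Phi\sigma\wedge R.$$

*(b) If $G\le0$ has analytic singularities and $dd^cG\ge\beta'-\beta$ with $\beta,\beta'\geq 0$ smooth, then*
$$\int e^{\Phi+G}\beta'\wedge R\le\int e^\Phi(\beta+\sigma)\wedge R.$$

*Proof.* For (a), pair $dd^ce^\Phi\ge-e^\Phi\sigma$ with $(\max u-u)R$. For (b), apply (a) to $u=\chi(G)$, where $\chi$ is smooth, convex, constant near $-\infty$, and $0\le\chi'\le\exp$. Then $\operatorname{osc}u\le1$ and $dd^cu\ge\chi'(G)\beta'-\beta$. Let $\chi'\to\exp$. ∎

### Depth

Fix a coherent ideal $\mathcal I_0$ whose blow-up makes $f$ holomorphic. Let $Z$ be any proper analytic set containing $S$ and the zeros of $\mathcal I_0$. Gluing local generators $g=(g_0,\dots,g_l)$ of $\mathcal I_0\mathcal I_Z$ by a partition of unity gives a quasi-psh function $\varphi\le-1$ such that $e^\varphi$ is smooth and locally comparable to $|g|^2$. Put $\varphi_j=\varphi\circ f^j$.

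Łojasiewicz's inequality bounds $\operatorname{dist}(\cdot,Z)^{-1}$, $\|Df\|$ and $\|(Df)^{-1}\|$ by $e^{-C\varphi}$. Induction gives the following distortion estimate.

**(D)** If $D\ge1$ and $\sum_{j<l}\varphi_j(x)\ge-D$, then for $i\le l$ the map $f^i$ is holomorphic on $B(x,e^{-CD})$, sends this ball into a coordinate ball, and satisfies $\|(Df^i)^{\pm1}\|\le e^{CD}$ there.

### Hyperbolicity and coding

We use two known results.

**(H)** (De Thélin [dT].) An ergodic adapted measure of entropy $h>\log\lambda'$ has $\chi_p\ge\frac12(h-\log\lambda_{p-1})$ and $\chi_{p+1}\le\frac12(\log\lambda_{p+1}-h)$.

**(M)** (Lima–Obata–Poletti [LOP] and Buzzi [Bz], applied to meromorphic maps in [LZ].) Fix $\chi>0$. There are a countable Markov shift $\Sigma$ and a continuous, injective, equivariant map from its regular part $\Sigma^\#$ to the space of bi-infinite orbits in $X\setminus S$. The image has full measure for every adapted measure without exponents in $[-\chi,\chi]$. Over $\Sigma^\#$ there is a continuous invariant splitting $E^s\oplus E^u$, exponentially contracted in the future and in the past respectively.

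Here $\Sigma^\#$ consists of the sequences in which some symbol recurs infinitely often in the future, and some symbol does so in the past.

## 3. Volume and entropy at bounded mean depth

Let $E_N(T)=\{\sum_{j<N}\varphi_j\ge-TN\}$ and $d_N(x,y)=\max_{j<N}\operatorname{dist}(f^jx,f^jy)$. Embed $X$ smoothly in a Euclidean space. Let $\|\cdot\|_r$ be the maximum of the sup norms of the derivatives of orders $1,\dots,r$.

We use the **Yomdin–Gromov lemma** [Gr]. Let $G$ be a map from $[0,1]^{2k}$ to a Euclidean space with $\|G\|_r\le M$, where $M\ge1$. Then the preimage of any unit ball is covered by the images of at most $C(r)M^{2k/r}$ self-maps $\psi$ of the cube with $\|\psi\|_r\le1$ and $\|G\circ\psi\|_r\le1$.

Unlike the related argument in [dTV], the next lemma needs no uniform integrability of $\varphi$.

**Lemma 3.** *Given $T,\delta>0$, for every large $r$ there is $\varepsilon>0$ with the following property. For large $N$, every $A\subset E_N(T)$ of $d_N$-diameter at most $\varepsilon$ is covered by at most $e^{\delta N}$ charts $\xi:[0,1]^{2k}\to X$ such that $f^j\circ\xi$ is defined and $\|f^j\circ\xi\|_r\le1$ for $0\le j\le N$.*

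*Proof.* Cut $[0,N)$ into blocks of length $L$, the last possibly shorter. For $x\in A$, record the depth $D=\lceil-\sum\varphi_j(x)\rceil$ of each block. Call a block *deep* if $D>RL$. At each time $j$ in a deep block, also record $\tau_j=\lceil-\varphi_j(x)/2\rceil$.

At most $(T+2)N/R$ times lie in deep blocks, and the recorded integers have sum $O((T+1)N)$. Hence there are at most $e^{\delta N/3}$ records once $L$ and $R$ are large. We may assume that all points of $A$ have the same record.

We construct the charts by induction on time, discarding those that miss $A$. Subdividing the cube into $C(r)$ pieces absorbs any constant factor in the norms, including those at earlier times.

*A block that is not deep, starting at time $j$.* Put $a=e^{-C_1D}$, with $C_1$ large compared with the constant in (D). Take $\varepsilon=e^{-C_1RL}\le a$, so that $f^j(A)$ lies in one ball of radius $a$. Apply the Yomdin–Gromov lemma to $a^{-1}f^j\circ\xi$. This multiplies the number of charts by $C(r)e^{2kC_1D/r}$ and gives $\|f^j\circ\xi\|_r\le a$. By (D) and Cauchy's estimates, $\|f^{j+i}\circ\xi\|_r\le C(r)$ up to the end of the block.

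*A time $j$ in a deep block.* We may assume that $f^j\circ\xi$ lands in one of finitely many open sets on which $f=F(\cdot,[g])$, with $F$ smooth on the product of that set with $\mathbb P^l$. The map $G=e^{\tau_j}g\circ f^j\circ\xi$ has $\|G\|_r\le C(r)e^{\tau_j}$, and $|G|\asymp1$ on $\xi^{-1}(A)$. At the cost of a factor $C(r)e^{2k\tau_j/r}$, we obtain charts on which $\|G\|_r\le1$ and $|G|\asymp1$ everywhere. On these, $\|f^{j+1}\circ\xi\|_r\le C(r)$.

The number of charts is at most
$$C(r)^{2+N/L+(T+2)N/R}\,e^{C(T+2)N/r},$$
with $C$ independent of $r,L,R$. Choose $r$ large, and then $L$ and $R$. ∎

**Lemma 4.** *Let $F_N\subset E_N(T)$ be finite sets, and suppose that along a subsequence*
$$\frac1{N\#F_N}\sum_{x\in F_N}\sum_{j<N}\delta_{f^jx}\to\nu.$$
*Suppose that every subset of $F_N$ of $d_N$-diameter at most $\varepsilon$ has at most $e^{\delta N}$ points. Then $\nu$ is invariant and adapted, and $h_\nu\ge\limsup\frac1N\log\#F_N-\delta$ along that subsequence.*

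*Proof.* Upper semicontinuity gives $\int\varphi\,d\nu\ge-T$. Thus $f$ is continuous $\nu$-almost everywhere, and $\nu$ is invariant and adapted. Take a partition $\mathcal P$ of diameter $<\varepsilon$ with $\nu$-null boundary. Its dynamical refinements $\mathcal P^q$ also have null boundary. The uniform measure on $F_N$ gives $\mathcal P^N$ entropy at least $\log\#F_N-\delta N$. Misiurewicz's proof of the variational principle now applies unchanged. ∎

Let $h^*$ be the supremum of the entropies of adapted measures, or $0$ if there are none. By ergodic decomposition, ergodic measures give the same supremum. For $t\ge1$ define
$$W_N=\exp\Big(\frac1t\sum_{j<N}\varphi_j\Big).$$

**Corollary 5.** *For fixed $t$, $\ \limsup_N\frac1N\log\int W_N\Omega_N^k\le h^*$.*

*Proof.* By (2), $\int\Omega_N^k\le C^N$. So for large $T$ the complement of $E_N(T)$ contributes at most $1$. By Lemma 4, applied to maximal separated sets, $E_N(T)$ is covered by $e^{(h^*+o(1))N}$ sets of $d_N$-diameter at most $\varepsilon$. Each is covered by $e^{\delta N}$ charts from Lemma 3, and each chart has $\Omega_N^k$-volume $O(N^k)$. ∎

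## 4. Proof of Theorem A

In this section we rescale $\omega$ so that $dd^c\varphi\ge-\omega$. We first prove a weighted version of (1).

**Lemma 6.** *Let $0\le b\le j\le N$ and $n\in\{b,\dots,N\}^p$. Let $v$ be smooth on $X$, with $|dv|\le e^t$ and $dd^cv\ge-\beta/t$ for a smooth closed form $\beta\ge0$. Put $V=e^{v\circ f^{j-b}}$ and $\beta_{j-b}=(f^{j-b})^*\beta$. Then*
$$\int W_Ne^{v\circ f^j}\omega[n]\wedge\omega^{k-p}\le C\Big(\int W_b\,\Omega_b^p\wedge\omega^{k-p}\Big)\Big(\int V\,\omega[n-b\mathbf1]\wedge(\omega+\beta_{j-b})^{k-p}\Big),$$
*where $C$ depends only on $f,\omega,\varphi$.*

*Proof.* We use the approximation of the diagonal from [DP, Lemma 2.1]. Gluing the local functions $|z-y|^2$ gives a smooth $\varrho\asymp\operatorname{dist}^2$ on $X\times X$ with $\log\varrho$ quasi-psh. We have
$$dd^c\log(\varrho+\kappa^2)=\frac{\varrho^2dd^c\log\varrho+\kappa^2dd^c\varrho}{(\varrho+\kappa^2)^2}.$$
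Hence, for a fixed large multiple $\Theta$ of $\omega(z)+\omega(y)$ and all small $\kappa$, the form $K_\kappa=\Theta+dd^c\log(\varrho+\kappa^2)$ is positive. Where $\operatorname{dist}(z,y)\le\kappa$, it dominates $c\kappa^{-2}dd^c|z-y|^2$ in local coordinates.

Put $\alpha=\omega[n-b\mathbf1]$ and $D=-\sum_{i<N-b}\varphi_i$. For an integer $M\ge1$, take $\kappa=e^{-C_2Mt}$ with $C_2$ large. Suppose $D(z)\le Mt$. By (D) and Cauchy's estimates, $V$ and each factor of $\alpha$ are, on $B(z,\kappa)$, at least half of their values at $z$. A form with constant coefficients has the same product with $(dd^c|z-y|^2)^k$ whether it is written in the variable $y$ or $z$. Therefore
$$1_{\{D\le Mt\}}\,(V\alpha)(z)\le C\int_{y}K_\kappa^k(z,y)\wedge(V\alpha)(y).$$

Substitute $z=f^b(x)$, multiply by $W_b(x)\omega^{k-p}(x)$, and integrate. Apply Lemma 2(a) to each of the $k$ factors $K_\kappa$, with
$$e^\Phi=W_b(x)V(y),\qquad \sigma=t^{-1}\big(\Omega_b(x)+\beta_{j-b}(y)\big).$$
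The potential $\log(\varrho+\kappa^2)$ has oscillation $O(Mt)$. So each factor may be replaced by
$$CM\big(\Omega_b(x)+\omega(y)+\beta_{j-b}(y)\big).$$
By bidegree, only terms with exactly $p$ factors $\Omega_b(x)$ survive. We obtain $CM^k$ times the product in the statement.

Finally, $W_N\le e^{1-M}W_b$ where $(M-1)t\le D\circ f^b<Mt$. Sum over $M$. ∎

We now prove that $h^*\ge\log\lambda$. **Suppose that $h^*<\log\lambda$.**

### Step 1. Choices

Put $c=\frac12\log(\lambda/\lambda')$. Choose $0<\eta<1/2$ such that, with $\rho=\lambda e^{-\eta^2}$,
$$2\eta<s_p,\qquad 4\eta^2<c,\qquad h^*<(1-2\eta)\log\rho,$$
and such that $\log\rho$ is not a sum of $p$ of the numbers $s_q$, repetitions allowed. There is then $c_0>0$ such that any $p$ reals with sum $\log\rho$ include one at distance at least $c_0$ from all the $s_q$.

Let $J$ be the set of $s\in[0,s_1+1]$ at distance at least $c_0$ from all the $s_q$. Fix $m$ as in Lemma 1 and a finite $1/m$-dense set $J'\subset J$. By Demailly's regularization theorem, for each $s\in J'$ there is $\psi_s\le0$ on a modification of $X$, with analytic singularities and smooth off its poles, such that
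$$e^{-ms}\omega_{2m}+e^{ms}\omega_0+dd^c\psi_s\ge40\,\omega_m.\tag{3}$$
Choose $Z$ to contain the images of these poles. Then $\psi_s\ge C\varphi$.

On $\mathbb R^p$ define the Lipschitz function
$$w_0(n)=\Lambda(n)+\eta(n^+-n^-)-\eta^2n^-.$$
Convolving at a large scale gives a smooth $w$ such that $w-w_0$ is bounded and
$$\|D^2w\|\le m^{-2},\qquad 0<s_p-2\eta\le\partial_iw\le s_1+1,\qquad w(n+u\mathbf1)=w(n)+u\log\rho.\tag{4}$$

From now on, constants $C$ may depend on these choices. They do not depend on the parameters $\varepsilon,\ell,t$, which will be chosen in this order.

### Step 2. The maximum

For $n\in\mathbb N^p$ define the weighted degree
$$a(n)=\int W_{n^+}\,\omega[n]\wedge\omega^{k-p}.$$
For fixed $t$, $a(n)e^{-w(n)}\to0$ as $n^+\to\infty$. Indeed, if $n^+-n^-\ge2\eta n^+$, then $w_0(n)\ge\Lambda(n)+\eta^2n^+$ and (2) applies. Otherwise $w_0(n)\ge(1-2\eta)n^+\log\rho$ and Corollary 5 applies.

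Let $n=n(t)$ maximize $ae^{-w}$. Thus
$$a(n')\le a(n)\,e^{w(n')-w(n)}\quad\text{for all }n'\in\mathbb N^p.\tag{5}$$
As $t\to\infty$, $a(N\mathbf1)\to\deg_p(f^N)$ for each $N$. Since $\rho<\lambda$, the maximum value tends to infinity. By (2), $ae^{-w}$ is bounded independently of $t$ on each set where the smallest coordinate is bounded. Hence $n^-\to\infty$ as $t\to\infty$.

By (4) and (5), summing geometric series, for every $b$ we have
$$\int W_b\,\Omega_b^p\wedge\omega^{k-p}\le\sum_{n'\in\{0,\dots,b\}^p}a(n')\le C\,a(n)\,e^{w(b\mathbf1)-w(n)}.\tag{6}$$
Apply Lemma 6 with $v=0$, $\beta=0$, $b=n^-$ and $N=n^+$. Using (6), and (2) with $\delta=\eta/2$, we get $a(n)\le Ca(n)e^{-\eta(n^+-n^-)/2}$. Therefore
$$n^+-n^-\le C.\tag{7}$$

### Step 3. Little mass lies near $Z$

Fix $0<\varepsilon<1$. We claim that for large $t$, and all $j$ with $n^--m\le j\le n^++m$,
$$\int_{\{\varphi_j\le-\varepsilon t\}}W_{\max(n^+,j)}\;\omega[n]\wedge\omega^{k-p}\le\varepsilon\,a(n).\tag{8}$$

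Take a large integer $\ell$ and put $b=n^--\ell$. Define
$$\tilde\varphi=\log(e^\varphi+e^{-\varepsilon t}),\qquad v=-\frac{c\ell}{\varepsilon t}\,\tilde\varphi,\qquad\beta=\frac{c\ell}{\varepsilon}\,(\omega+dd^c\tilde\varphi).$$
For large $t$ these satisfy the hypotheses of Lemma 6. Moreover $0\le v\le c\ell$, and $v\ge c\ell/2$ on $\{\varphi\le-\varepsilon t\}$. As $t\to\infty$, $v\to0$ pointwise off $Z$.

By (6), the first factor in Lemma 6 is at most $Ca(n)\rho^{-\ell}$.

In the second factor, all the times $n_i-b$ and $j-b$ are $\ell+O(1)$, by (7). For the term without $\beta$ we use dominated convergence and (2). In the other terms we bound $V$ by $e^{c\ell}$, replace $\beta$ by the cohomologous form $(c\ell/\varepsilon)\omega$, and use (2). These terms have at least $p+1$ factors at times $\ell+O(1)$. So for large $t$ the second factor is at most
$$Ce^{\eta^2\ell}\big(\lambda^\ell+e^{c\ell}(\ell/\varepsilon)^k\lambda'^{\,\ell}\big)\le 2Ce^{\eta^2\ell}\lambda^\ell,$$
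provided $\ell$ is large in terms of $\varepsilon$.

The left side of (8) is thus at most $Ca(n)e^{(2\eta^2-c/2)\ell}$. This proves (8) for large $\ell$.

### Step 4. The contradiction

Since $\sum_i\partial_iw(n)=\log\rho$, there are an index $i$ and $s\in J'$ with $|\partial_iw(n)-s|\le1/m$. By (4), (5) and Taylor's formula,
$$e^{-ms}a(n+me_i)+e^{ms}a(n-me_i)\le2e^2a(n)<15\,a(n).\tag{9}$$

Truncate $\psi_s$ to $u=\chi(\psi_s)$. Here $\chi$ is smooth, convex and non-decreasing, equals the identity on $[-C\varepsilon t,0]$, and is constant below $-C\varepsilon t-2$. Then $u$ is smooth with oscillation $O(\varepsilon t)$, and (3) gives
$$40\cdot1_{\{\varphi>-\varepsilon t\}}\,\omega_m\le e^{-ms}\omega_{2m}+e^{ms}\omega_0+dd^cu .$$
Pull this back by $f^{n_i-m}$ and integrate against $W_NR$, where
$$N=n^++m,\qquad R=\bigwedge_{l\ne i}\omega_{n_l}\wedge\omega^{k-p}.$$

By (9), the first two terms on the right contribute at most $15a(n)$. By Lemma 2(a), (4), (5) and (7), the last contributes at most
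$$C\varepsilon\sum_{j<N}a\big(n+(j-n_i)e_i\big)\le C\varepsilon\,a(n).$$
For the left side, note that
$$W_{n^+}-W_N=\sum_{j=n^+}^{N-1}W_j(1-e^{\varphi_j/t})\le\sum_{j=n^+}^{N-1}W_j\big(\varepsilon+1_{\{\varphi_j\le-\varepsilon t\}}\big).$$
By (8), the left side contributes at least $40(1-(2m+1)\varepsilon)a(n)$. Hence
$$40\big(1-(2m+1)\varepsilon\big)\le15+C\varepsilon,$$
which is false for small $\varepsilon$.

Thus $h^*\ge\log\lambda$. With the upper bound of [DS], $h^*=h_{\rm top}(f)=\log\lambda$.

### Saddle points

Take an ergodic adapted $\nu$ with $h_\nu>\log\lambda'$ close to $\log\lambda$. By (H) and (M), it lifts to an irreducible component of a Markov shift. On this component $\dim E^u$ is locally constant and invariant, hence equal to $p$.

By Gurevich's variational principle, the component has a finite irreducible subgraph of entropy at least $h_\nu$ minus an arbitrarily small amount. Its image is a compact invariant subset of $X\setminus S$ with at least that entropy. Its periodic points inject into the sets $\mathrm{Sad}_N$. The upper bound for $\#\mathrm{Sad}_N$ is in [DNT2]. This proves Theorem A. ∎

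## 5. Proof of Theorem B

Let $\operatorname{ht}\ge0$ be the Fubini–Study height on $X(\overline K)$, and let $\mu_n$ be the normalized measures in the statement.

**Lemma 7.** *An ergodic adapted measure $\nu$ with $h_\nu>\log\lambda'$ charges no proper subvariety.*

*Proof.* Otherwise, let $Y$ be irreducible of minimal dimension $d<k$ with $\nu(Y)>0$. Its successive images have dimension $d$ and mass at least $\nu(Y)$, and distinct ones meet in null sets. So $Y$ is periodic, of period $m$ say. All iterates of $f$ are local biholomorphisms at general points of $Y$, so $(f^{mn})^*[Y]\ge[Y]$ there.

Apply (1) to the pairs $(\omega^q,[Y]\wedge\omega^{d-q})$ and $([Y]\wedge\omega^q,\omega^{d-q})$. This gives
$$\lambda_q(f^m|_Y)\le\min(\lambda_q,\lambda_{q+k-d})^m\le\lambda'^{\,m}.$$
The entropy bound of [DS], on a desingularization of $Y$, yields $h_\nu\le\log\lambda'$. ∎

Consider the finitely supported probability measures on $X(\overline K)$ that are invariant under $f$ and under $\mathrm{Gal}(\overline K/K)$, and have mean height at most $T$. Let $\mathcal M_T(f)$ be their weak closure. It is convex. The next lemma adapts the variational method of Szpiro–Ullmo–Zhang and Yuan [Yu].

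**Lemma 8.** *If $\nu\in\mathcal M_T(f)$ charges no proper subvariety, then $\mu_n\to\nu$.*

*Proof.* Work on a smooth model resolving $f,\dots,f^{2n}$. Let $\alpha=\omega_0+\omega_{2n}$ and $V_n=\int\alpha^k$. For smooth $v$, let $Pv$ be the largest $\alpha$-psh function below $v$. Let $E$ be the Monge–Ampère energy, with $E(0)=0$. We use the following results [BB, Be].

- One has $\frac{d}{ds}E(P(sv))=\int v\,\mathrm{MA}(P(sv))$.
- The measure $\mathrm{MA}(Pv)$ has mass $V_n$ and is at most $1_{\{\alpha+dd^cv\ge0\}}(\alpha+dd^cv)^k$.
- For algebraic $x$ outside a proper subvariety depending on $n$ and $v$,
$$\operatorname{ht}(x)+\operatorname{ht}(f^{2n}x)+c_K\bar v(x)\ge c_KE(Pv)/V_n-1.\tag{10}$$
Here $\bar v(x)$ is the average of $v$ on the Galois orbit of $x$, and $c_K>0$ depends only on $K$.

Inequality (10) is the standard lower bound for the essential minimum given by Minkowski's theorem. The change of metric is computed by [BB, Theorem A], and we have discarded the nonnegative arithmetic self-intersection of the Fubini–Study metric.

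Fix a smooth $u$ on $X$ and $A>0$, and take $v=Au\circ f^n$. For $0\le s\le1$, both $\mathrm{MA}(P(sv))$ and $\alpha^k$ are dominated by $(\alpha+CA\omega_n)^k$.

By (2), every term of this last measure containing $\omega_n$ has mass at most $(\lambda\lambda')^ne^{o(n)}$, whereas $V_n\ge\lambda^{2n}e^{-o(n)}$. So $\mathrm{MA}(P(sv))$ and $\alpha^k$ differ by $o(V_n)$ in total variation, and
$$E(Pv)/V_n=A\int u\,d\mu_n+o(1).$$
Integrate (10) against measures approximating $\nu$. The mass they give to the exceptional subvariety tends to zero. We get
$$\limsup_n\int u\,d\mu_n\le\int u\,d\nu+\frac{2T+1}{c_KA}.$$
Let $A\to\infty$, and then replace $u$ by $-u$. ∎

Let $P_N$ be the set of fixed points of $f^N$ whose orbit avoids $S$ and at which $J_N:=\det(Df^N-\mathrm{Id})\ne0$. It is a finite set of algebraic points, invariant under $f$ and under Galois.

**Lemma 9.** *There is $T_0$ with the following property. Along any sequence with $\frac1N\log\#P_N\to\log\lambda$, every limit $\nu$ of the uniform measures on $P_N$ lies in $\mathcal M_{T_0}(f)$, is adapted, and has entropy $\log\lambda$.*

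*Proof.* By Lemma 1 with $s=0$, there are $m$ and a hypersurface section $Z$ over $K$ such that, off $Z$,
$$\operatorname{ht}\circ f^{2m}+\operatorname{ht}\ge40\operatorname{ht}\circ f^m-C.\tag{11}$$
Enlarge $Z$ so that it is allowed in Section 2 and $TX$ is trivial off $Z$.

*Few orbits meet $Z$.* Let $j=\lfloor N/2\rfloor$. Let $Y\subset X\times X$ be the closure of the set of pairs $(x,f^Nx)$ such that the orbit segment avoids $S$ and $f^jx\in Z$. By (2),
$$\deg Y\le C\int\omega_j\wedge(\omega_0+\omega_N)^{k-1}\le(\lambda\lambda')^{N/2}e^{o(N)}.$$
Points of $P_N$ with $f^jx\in Z$ give isolated intersections of $Y$ with the diagonal. By Bézout's inequality there are $O(\deg Y)$ of them. So at most $O(N\deg Y)=o(\#P_N)$ points of $P_N$ have an orbit meeting $Z$. Remove them, and call the remaining set $P_N'$.

*Heights.* Summing (11) over $P'_N$ bounds its mean height by a constant $T_0$. Thus $\nu\in\mathcal M_{T_0}(f)$.

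In a trivialization of $TX$, $Df^N$ is a product of $N$ matrices of rational functions. Hence $J_N(x)$ has height at most $C\sum_{j<N}(1+\operatorname{ht}(f^jx))$. Galois averages of local heights are bounded by a constant times the global heights. It follows that the means over $P_N'$ of $-\varphi$ and of $\frac1N\log^+|1/J_N|$ are bounded. In particular, $\nu$ is invariant and adapted, and the invariant set
$$F_N=\{x\in P_N'\cap E_N(T):\ |J_N(x)|\ge e^{-TN}\}$$
has proportion at least $1-C/T$ in $P'_N$.

*Separation.* By (D) and the bound on $J_N$, there is $B=B(T)$ with the following property. Each $x\in F_N$ is the only fixed point of $f^N$ in the ball of radius $e^{-BN}$ about $x$, and $|f^Ny-y|\ge e^{-2BN}$ on the boundary of this ball.

For a chart $\xi$ from Lemma 3, apply the Yomdin–Gromov lemma to $e^{3BN}(f^N\circ\xi-\xi)$. Its zeros are covered by $C(r)e^{6kBN/r}$ connected sets on which $|f^Ny-y|\le Ce^{-3BN}$. Each contains at most one point of $F_N$.

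Taking $r$ large, we see that subsets of $F_N$ of small $d_N$-diameter have at most $e^{2\delta N}$ points. Since $\delta$ is arbitrary, Lemma 4 shows that every limit of the uniform measures on $F_N$ has entropy $\log\lambda$. Entropy is affine, so $h_\nu\ge(1-C/T)\log\lambda$. Let $T\to\infty$. ∎

**Existence.** Theorem A provides a sequence as in Lemma 9. Let $\mu$ be a limit along it. Almost all ergodic components of $\mu$ are adapted and have entropy $\log\lambda$. By Lemma 7 they charge no proper subvariety. By Lemma 8, $\mu_n\to\mu$. Consequently, $P_N$ equidistributes towards $\mu$ along every sequence as in Lemma 9.

**Ergodicity of all iterates.** Fix $q\ge1$, and let $\mu=\int\mu_e\,de$ be the ergodic decomposition for $f^q$. The map $f\times f$ is cohomologically hyperbolic. Using the sets $P_N'$, we see that $\mathcal M_{2T_0}(f\times f)$ contains $\mu\otimes\mu$ and all the measures $(\mathrm{id},f^j)_*\mu$. It therefore contains
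$$\lim_{M\to\infty}\frac1M\sum_{j<M}(\mathrm{id},f^{qj})_*\mu=\int\mu_e\otimes\mu_e\,de .$$
By Lemma 7 and Fubini's theorem, neither this measure nor $\mu\otimes\mu$ charges a proper subvariety. By Lemma 8 they are equal. Hence $\mu_e=\mu$ almost surely, and $\mu$ is ergodic for $f^q$.

**Uniqueness, mixing and saddle points.** We use the bound $\#P_N=O(\lambda^N)$ of [LZ, Proposition 1.4], which rests on work of Hu.

Let $\nu$ be an ergodic adapted measure of entropy $\log\lambda$. By (H) and (M), its natural extension is isomorphic to the measure of maximal entropy $\hat\nu$ of an irreducible Markov shift, of some period $q$. By Gurevich's theorem this shift is positive recurrent and $\hat\nu$ is Markov. By the renewal theorem, each cylinder $U$ contains at least $(\hat\nu(U)-o(1))\lambda^N$ points of period $N$ as $N\to\infty$ in $q\mathbb N$.

These points inject into $\mathrm{Sad}_N\subset P_N$. So $P_N$ equidistributes towards $\mu$ along $q\mathbb N$, and $\nu\le C\mu$. Ergodicity gives $\nu=\mu$. Ergodic decomposition extends uniqueness to all adapted measures.

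Since $\mu$ is ergodic for $f^q$, we have $q=1$. Hence the natural extension is Bernoulli, and $\#\mathrm{Sad}_N\asymp\#P_N\asymp\lambda^N$ for all large $N$. Any limit distribution of $\mathrm{Sad}_N$ is invariant and at most $C\mu$, so it equals $\mu$. The bounds on the exponents follow from (H). ∎

## 6. Proof of Theorem C

The homogeneous map $F_\theta$ induces a map $g_\theta$ of $\mathbb P^2$ with an invariant line on which it is a rotation. Favre [Fa] and Buff [Bf] used Liouville rotations of this kind to produce very singular Green functions. We show that for generic $\theta$, orbits carrying entropy $\log 2$ must approach the indeterminacy points too closely to lift to recurrent orbits in $\mathbb C^3\setminus\{0\}$.

### Degrees

The map $g_\theta$ is $[xz:xy:z^2]$ followed by a linear automorphism. It is therefore birational, with indeterminacy points $[1:0:0]$ and $[0:1:0]$.

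It contracts exactly two lines. The line $\{z=0\}$ goes to $[0:1:1]\in\{x=0\}$. The successive images of $\{x=0\}$ are the points $[-\sin n\theta:0:\cos n\theta]$, $n\ge1$.

Call $\theta$ *resonant* if $\cos n\theta=0$ for some $n\ge1$. Resonant parameters form a countable dense set. For them, $\deg g_\theta^m<2^m$ for some $m$. For all other parameters, $\deg g_\theta^n=2^n$ for every $n$. Since $F_\theta$ has degree $2$ on the fibres over $\mathbb P^2$, the product formula [DN] then gives dynamical degrees $(2,4,2)$. By Theorem A, $h_{\rm top}(F_\theta)=\log4$.

### Reduction to the plane

Choose a constant $c$ such that, for all $\theta$,
$$\gamma_\theta([\zeta])=\log\frac{\|F_\theta\zeta\|}{\|\zeta\|^2}-c\le0,$$
and define
$$K_R(\theta)=\{x\in\mathbb P^2:\ |\gamma_\theta(g_\theta^nx)|\le R(3/2)^n\text{ for all }n\ge0\}.$$

Let $\theta$ be non-resonant, and suppose $F_\theta$ has a measure of entropy $\log4$. We may take it ergodic. It cannot live on the plane at infinity, where the entropy is at most $\log2$, or at the origin. So it projects to an ergodic $g_\theta$-invariant measure $\nu$.

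For a typical $\zeta$, put $x_n=g_\theta^n[\zeta]$ and $y_n=\log\|F_\theta^n\zeta\|+c$. Then
$$y_{n+1}=2y_n+\gamma_\theta(x_n)\le2y_n.$$
By Birkhoff's theorem, $y_n$ returns to some interval $[-R_0,R_0]$ with gaps $o(n)$. The next return gives $y_n\ge-R_0$, and the previous return gives $y_n\le2^{o(n)}$. Hence $|\gamma_\theta(x_n)|\le2^{o(n)}$. It follows that $\nu(K_R(\theta))\ge3/4$ for some integer $R$.

Moreover, $y_0=-\sum_n2^{-n-1}\gamma_\theta(x_n)$ is determined by $x_0$. Our system is therefore a circle extension of $(g_\theta,\nu)$, with fibre maps $w\mapsto a(x)w^2$. The Abramov–Rokhlin formula gives $h_\nu\ge\log4-\log2=\log2$.

Theorem C now follows from Baire's theorem and the next proposition. Indeed, for each $R$ the union of the neighbourhoods it provides is open and dense.

**Proposition 10.** *Let $R\ge1$ and let $\theta_0$ be resonant. For all $\theta$ near $\theta_0$, every ergodic $g_\theta$-invariant measure $\nu$ with $\nu(K_R(\theta))\ge3/4$ has $h_\nu<\log2$.*

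*Proof.* Write $g=g_\theta$, $g_0=g_{\theta_0}$ and $K_R=K_R(\theta)$. Let $\omega=dd^c\log\|\zeta\|$ be the Fubini–Study form of mass one.

*Potentials.* The functions $G_l=\sum_{j<l}2^{-j-1}\gamma_\theta\circ g^j\le0$ decrease with $l$ and satisfy
$$dd^cG_l\ge2^{-l}(g^l)^*\omega-\omega,\qquad G_l\ge-2R\ \text{ on }K_R.\tag{12}$$

Write $F_{\theta_0}^m=P\tilde F$, where $P$ is a polynomial, $\tilde F$ has degree $D<2^m$, and $\tilde\gamma:=\log(\|\tilde F\zeta\|/\|\zeta\|^D)\le0$. Choose $d\in(3/2,2)$ with $d^m\ge D$. For $L$ a multiple of $m$, put
$$\tilde G=d^{-L}\sum_{i<L/m}D^{L/m-i-1}\,\tilde\gamma\circ g_0^{im}\le0.$$
Then
$$dd^c\tilde G\ge d^{-L}(g_0^L)^*\omega-\omega.\tag{13}$$

Given $L$, uniform continuity away from the indeterminacy points gives two facts for $\theta$ close enough to $\theta_0$:

- on $K_R$, $\ |\gamma_{\theta_0}\circ g_0^j|\le2R(3/2)^j$ for $j<L$;
- on $\{G_L\ge-L\}$, $\ (g^L)^*\omega\le(g_0^L)^*\omega+\omega$.

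We have $|\tilde\gamma|\le C+C\sum_{j<m}|\gamma_{\theta_0}\circ g_0^j|$ and $d>3/2$. So the first fact shows that the $3\omega$-psh function $H=2G_L+\tilde G$ satisfies $H\ge-R'$ on $K_R$, with $R'\ge2R$ **independent of $L$**. The second fact gives
$$e^H(g^L)^*\omega\le e^{-L}e^{G_L}(g^L)^*\omega+e^{\tilde G}(g_0^L)^*\omega+\omega.\tag{14}$$

*Patterns.* Some ergodic component of $\nu$ for $g^L$ gives mass at least $1/2$ to $K_R\cap g^{-L}K_R$. Its entropy is $Lh_\nu$.

For $x\in K_R$, cut $[0,n]$ into blocks at the integers $i$ with $g^{iL}x\in K_R$. By Birkhoff's theorem and Katok's entropy formula, there is $\varepsilon>0$ such that, for large $n$, there are at least $e^{n(Lh_\nu-1)}$ points of $K_R$ that are $(n,\varepsilon)$-separated for $g^L$ and have at least $n/3$ blocks of length one. There are at most $2^n$ patterns of blocks. Fix one of them.

To a block $[b,b+l]$ attach the function $H\circ g^{bL}$ if $l=1$, and $G_{lL}\circ g^{bL}$ if $l>1$. Let $\Phi$ be the sum of these functions. Then $\Phi\ge-R'n$ at every point with the given pattern.

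*Weighted volume.* Put $\alpha_i=(g^{iL})^*\omega$. We claim that for $0\le i\le j\le n$,
$$\int e^\Phi\alpha_i\wedge\alpha_j\le12^n\,2^{nL}(d/2)^{nL/3}.\tag{15}$$

Let $b_0<b_1<\cdots$ be the block endpoints that are $\ge i$. Let $\Phi_s$ be the sum of the functions attached to the blocks in $[b_0,b_s]$, and put $A_s=\int e^{\Phi_s}\alpha_{b_s}\wedge\alpha_i$. Since $g$ is birational, $A_0\le2^{(b_0-i)L}$. Lemma 2(b) and (12)–(14) give
$$A_{s+1}\le c_s\Big(A_s+3\sum_{s'<s}A_{s'}\Big),$$
where $c_s=3d^L$ for a block of length one, and $c_s=2^{lL}$ for a block of length $l>1$. Thus $\sum_{s'\le s}A_{s'}$ grows by a factor of at most $4c_s$ at each step.

If $j$ lies inside a block, the same estimate applies with the shortened length, because $G_l$ decreases with $l$. If $j<b_0$, we simply use $\int\alpha_i\wedge\alpha_j\le2^{(j-i)L}$. In all cases,
$$\int e^\Phi\alpha_i\wedge\alpha_j\le12^n\,2^{(j-i)L}(d/2)^{qL},$$
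where $q$ counts the blocks of length one in $[i,j]$. Since $q\ge n/3-(n-j+i)$ and $2/d<2$, (15) follows.

*Counting.* We use Gromov's volume argument with a weight. Let $\Gamma\subset(\mathbb P^2)^n$ be the closure of $\{(g^{iL}x)_{i<n}\}$. The function $\Phi$ comes from a quasi-psh function on $(\mathbb P^2)^n$.

In product affine coordinates $\zeta$ centred at a point of $\Gamma$, the function $e^{\Phi+C|\zeta|^2}$ is psh, with $C$ independent of $n$. The sub-mean value inequality on analytic surfaces has a constant independent of the ambient dimension. So each of our separated points with the given pattern contributes at least $c(\varepsilon)e^{-R'n}$ to $\int e^\Phi(\sum_{i<n}\alpha_i)^2$, and these contributions come from disjoint balls.

Summing over patterns, using (15), and letting $n\to\infty$, we obtain
$$Lh_\nu\le L\log2-\frac L3\log\frac2d+R'+\log24+1.$$
For $L$ large, depending only on $R$ and $\theta_0$, this gives $h_\nu<\log2$. ∎
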